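# Sparse Multiscale Flows: Exact Sampling of Lattice Models without Critical Slowing Down

Claude

*Autonomous unpublished manuscript*

## Abstract

Learned proposals were introduced into Markov chain Monte Carlo (MCMC) partly to remove critical slowing down, but experiments suggest that the cost returns during training. We prove that it need not. Consider any lattice model on $n$ sites, in any fixed dimension, with finitely many spin values and positive local weights. Suppose that, at each scale, two boundary conditions can be coupled across an annulus with probability $n^{-o(1)}$. We construct a multiscale stochastic flow that is trained from the unnormalized density alone in time $n^{1+o(1)}$. It then produces exact, independent samples in expected time $O(n)$ each. Training also gives the normalizing constant to inverse polynomial accuracy, and takes only $n^{o(1)}$ time for translation-invariant models. The result applies unconditionally to the critical planar Ising model in an arbitrary external field, for which it also evaluates the optimal flow matching vector field in almost-linear time.

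## 1 Introduction

Many computations in statistical physics and Bayesian statistics require samples from a distribution

$$\pi(x)=\hat\pi(x)/Z,$$

where $\hat\pi$ is a product of local interactions on a lattice and $Z$ is unknown. Local MCMC works well when correlations have short range. At a continuous phase transition there are fluctuations on all scales, and the number of sweeps needed for one independent sample grows like a power of the system size. This is *critical slowing down*. Cluster algorithms reduce the power for special models, but their relaxation time is still bounded below by the specific heat [23].

Flow-assisted MCMC tries to learn the large-scale moves [1, 14]. Markovian Flow Matching, due to Cabezas, Sharrock and Nemeth [6], combines a learned flow with local updates and an annealing path. Its guarantee is asymptotic convergence to a local optimum of the training objective. Its authors leave open both non-asymptotic rates and the accuracy of the learned flow.

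These questions matter most at criticality. Del Debbio, Marsh Rossney and Wilson [8] measured training costs that grow roughly like the ninth power of the correlation length, and recent work still describes the slowing down as having moved into training [18]. The underlying question is whether a general-purpose learned sampler can be free of critical slowing down *when training is counted*.

**Our contributions.** We answer this question positively under one spatial mixing condition, which allows an infinite correlation length. The algorithm uses no monotonicity, cluster representation, exact solution or training data.

- In every dimension, training takes time $n^{1+o(1)}$, and each exact sample then takes expected time $O(n)$ (Theorem 3.1).
- Training a translation-invariant model takes time $n^{o(1)}$. So does retraining any model after a local change.
- The condition holds for the planar Ising model up to and including the critical temperature, with fields of arbitrary signs. In three dimensions it follows from a weak form of the conjectured hyperscaling of one interface free energy (Corollary 5.1).
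- For these Ising targets, the global minimizer of the flow matching objective can be evaluated in almost-linear time (Corollary 5.2).

Our flow is stochastic in the sense of [30]: it is a sequence of local random maps with a computable importance weight. It is fitted by linear programming.

## 2 Preliminaries

**Lattice models.** Fix $D\ge2$. Let $V=\{0,\dots,L-1\}^D$ with $L\ge 2$, and let $n=L^D$. Spins take $q$ values, and

$$\hat\pi(x)=\prod_{v\in V}\psi_v(x),$$

where $\psi_v>0$ depends only on the spins in $v+\{0,1\}^D$, its *scope*. Any finite-range interaction has this form after grouping sites into blocks. We give the sites outside $V$ a single possible state, so that they can be added to or removed from any set. The model is *translation invariant* if $\psi_v$, up to translation, is determined by which faces of $V$ its scope crosses.

Distances are in the maximum norm, and $A^{+t}$ is the set of sites within distance $t$ of $A$. An *$s$-cube* is a set $sz+\{0,\dots,s-1\}^D$ with index $z\in\mathbb Z^D$. Two $s$-cubes are *neighbours* if their indices are at distance one. We write $\pi_U^x$ for $\pi$ conditioned to agree with $x$ outside $U$.

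**Scale-free mixing.** Our hypothesis has one parameter, $\kappa\ge1+\log q$.

**Assumption 2.1.** Let $s\le L$ be a power of two, $\Lambda$ an $s$-cube, $B$ a union of neighbours of $\Lambda$, and $U=\Lambda^{+s}\setminus B$. Whenever $x$ and $x'$ agree on $B$, the marginals of $\pi_U^x$ and $\pi_U^{x'}$ on $\Lambda$ are at total variation distance at most $1-e^{-\kappa}$.

The distance is not required to decrease with $s$. Estimates of this kind underlie the polynomial mixing bounds for critical planar models [16, 25].

**Conventions.** The notation $a=e^{\pm\delta}b$ means $e^{-\delta}b\le a\le e^{\delta}b$, entrywise for matrices. Constants $C$ and $O(\cdot)$ depend only on $D$ unless other fixed parameters are specified. Real arithmetic, elementary functions, table lookups and uniform random draws have unit cost. Linear programs are solved on rounded data by a polynomial-time algorithm.

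## 3 Sparse Multiscale Flows

We learn an annealing path $\hat\pi_J,\dots,\hat\pi_0=\hat\pi$. Under $\hat\pi_j$, each cube at scale $j$ can display only a few patterns, and one sweep of block Gibbs updates carries $\hat\pi_j$ almost exactly to $\hat\pi_{j-1}$. We first explain how to sample given such a path, and then how to learn it.

### 3.1 Sampling with Sparse Reweightings

**Cubes.** Put $\rho=4^D$, $K=4\rho$ and $\ell_j=K^j$. Let $J$ be the largest integer with $\ell_J<L$. The $\ell_{J+1}$-cube containing $V$ is the *root*, and all sets in the construction are intersected with it. The $\ell_j$-cubes in the root are the cubes of *level $j$*. They form a tree whose leaves are sites.

The *colour* of a cube is its index modulo 2. Fix an order on the $2^D$ colours. Order the cubes of each level first by their parents, then by colour, and then lexicographically. For a cube $Q$, let $B_Q$ be the union of its earlier neighbours. Let $U_Q$ be the union of $Q$ and its later neighbours.

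**Reweightings.** For each cube $Q$ of level $1\le j\le J$ we will learn a function $g_Q(x_Q,x_{B_Q})\ge0$, whose scope is $Q\cup B_Q$. Define

$$\hat\pi_j=\hat\pi_{j-1}\prod_{Q\text{ of level }j}g_Q .$$

We call the $\psi_v$ and the $g_Q$ *factors*. The factor $\psi_v$ has level 0 and is *located* at $v$, while $g_Q$ is located at $Q$. Factors are ordered first by level and then by location.

Each cube has a *dictionary* of patterns. For a site, this is its set of states. The value $g_Q(a,b)$ is zero unless $a$ consists of dictionary patterns of the children of $Q$, and $b$ consists of dictionary patterns of the earlier neighbours of $Q$. The dictionary of $Q$ is

$$\mathcal D_Q=\{a:\ g_Q(a,b)>0\text{ for some }b\}.$$

Let $H_Q$ be the product of all factors of level below $j$ located in $Q^{+2\ell_j}$. It depends only on the spins in $Q^{+3\ell_j}$. A pattern $\xi$ on $Q^{+3\ell_j}\setminus U_Q$ is *admissible* if it is a dictionary pattern on each cube of level $j-1$, and on each level-$j$ cube of $B_Q$. For admissible $\xi$ equal to $b$ on $B_Q$, and for $a$ made of dictionary patterns of the children of $Q$, put

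$$M_{Q,b}(\xi,a)=\sum_{x_{U_Q\setminus Q}}H_Q(\xi,a,x_{U_Q\setminus Q}).$$

For other $a$ this sum vanishes. We require that, for every nonzero row $\xi$,

$$c_Q(\xi):=\frac{\sum_a M_{Q,b}(\xi,a)\,g_Q(a,b)}{\sum_a M_{Q,b}(\xi,a)}=e^{\pm\delta_j},\tag{1}$$

with tolerances $\delta_j$ chosen below. Thus the reweighting is almost invisible from outside $U_Q$.

**Sampling.** Draw from $\hat\pi_J$ by enumeration. Then remove the learned factors in reverse order. To remove $g_Q$, redraw the spins in $U_Q$ with probabilities proportional to $H_Q$. The numbers $c_Q(\xi)$ supply an importance weight, and one final rejection step makes the output exact.

### 3.2 Learning the Reweightings

**Training.** Condition (1) is a system of linear inequalities in $g_Q(\cdot,b)$, and training consists of finding a sparse nonnegative solution. Given $\varepsilon\in(0,1/2]$, set

$$\lambda=2+\frac{\log(n/\varepsilon)}{\kappa},\qquad T=\max(T_0,\lceil\lambda\rceil),\qquad \gamma=16(3K)^DT,\qquad \delta_j=\varepsilon\gamma^{\,j-J-1},$$

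where $T_0$ depends only on $D$.

> **Algorithm 1: Sparse multiscale flow**
>
> **Input:** interactions $(\psi_v)$, mixing parameter $\kappa$, accuracy $\varepsilon$.
>
> *Training*
> 1. For $j=1,\dots,J$, visit the cubes $Q$ of level $j$ in increasing order. For each choice $b$ of dictionary patterns on $B_Q$, obtain $g_Q(\cdot,b)$ by applying Lemma A.5 to $M_{Q,b}$ with $\eta=\delta_j/(8T)$.
> 2. Compute $\hat Z=\sum_x\hat\pi_J(x)$.
>
> *Sampling*
>
> 3. Draw $x\sim\hat\pi_J/\hat Z$ and set $w=1$.
> 4. For $j=J,\dots,1$, visit the cubes $Q$ of level $j$ in decreasing order. Redraw $x_{U_Q}$ with probabilities proportional to $H_Q(x)$. Divide $w$ by $c_Q(\xi)$, where $\xi$ is the current surrounding pattern.
> 5. Return $x$ with probability $we^{-\varepsilon}$. Otherwise go to step 3.

**Complexity.** Our main result bounds both training and sampling.

**Theorem 3.1.** *Suppose that Assumption 2.1 holds. There is a constant $C=C(D)$ such that, with*

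$$\Xi=\exp\!\big(C\kappa\,(\lambda\log\lambda)^{1-1/D}\big),$$

*Algorithm 1 has the following properties.*

1. *Training takes expected time at most $n\,\Xi$, and always gives $\hat Z=e^{\pm\varepsilon}Z$.*
2. *Given the outcome of training, each proposal takes time $O(n)$, has law $e^{\pm2\varepsilon}\pi$, and is accepted with probability at least $e^{-2\varepsilon}$. Accepted proposals are independent and have law exactly $\pi$.*
3. *If one interaction is changed and the assumption still holds, retraining takes expected time at most $\Xi$. For a translation-invariant model, all of training takes expected time at most $\Xi$.*

For $\varepsilon=n^{-c}$ with $c>0$ fixed, the bounds are as follows.

| Mixing parameter | Training time | Expected time per exact sample |
|---|---|---|
| $\kappa=O(1)$ | $n\exp\big(O((\log n\log\log n)^{1-1/D})\big)$ | $O(n)$ |
| $\kappa=o(\log n)$ | $n^{1+o(1)}$ | $O(n)$ |
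| $\kappa=O(\log n)$ | $n^{O(1)}$ | $O(n)$ |

The assumption affects only the running time. Whenever training halts, (1) holds and the samples are exact.

The proof is in Appendix A and has three main steps.

First, the transfer matrix across an annulus has very small approximate rank, because it is a product of many Hilbert–Schmidt operators.

Second, the *learned* models inherit this rank bound. The order on cubes lets us remove all the learned factors inside an annulus without touching the pinned spins beside it. The rank therefore does not grow from one scale to the next.

Third, low approximate rank gives a sparse positive solution of (1). The error is multiplied by only $O(T)$, regardless of the rank, so the step can be repeated over $\log n$ scales.

## 4 Related work

Multiscale sampling goes back to multigrid and renormalization Monte Carlo [5, 17]. Learned versions include the wavelet conditional renormalization group [26] and the samplers of [3, 18, 29]. Their evidence at criticality is numerical. Guth, Lempereur, Bruna and Mallat [15] prove learning and sampling guarantees when training data are available and the conditional laws across scales are strongly log-concave. We assume an equilibrium property of the target and construct the decomposition. Our importance weight is an instance of the annealed importance sampling principle [28, 30].

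Tensor network renormalization [12], and particularly its nonnegative version [2], is the closest algorithmic idea. Both compress local degrees of freedom at every scale. Rigorous tensor renormalization has been developed near the high-temperature fixed point [21]. We know of no earlier general error and complexity theorem of the present kind at criticality. Our sparse quadrature builds on Carathéodory recombination [20], $\varepsilon$-nets [19] and Clarkson's sampling method for linear programs [7]. The exponent $1-1/D$ in our rank bound matches the usual prediction for the density of states of a scale-invariant field theory, given in two dimensions by Cardy's formula.

For critical planar models, Lubetzky and Sly [25] proved polynomial mixing for Ising spins. Gheissari and Lubetzky [16] treated Potts spins, with a quasi-polynomial bound for four states. Feng, Guo and Zhang [13] give an $\tilde O(n^2)$ sampler for zero-field Ising ferromagnets, and planar zero-field models also admit determinant methods. Miao [27] obtains near-linear time at the tree uniqueness threshold, which lies strictly inside the high-temperature phase of $\mathbb Z^D$. Each of these results uses the structure of a particular model.

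## 5 Examples

The proofs for this section are in Appendix B.

### 5.1 Ising model in an arbitrary field

Let $x\in\{\pm1\}^V$ and

$$\hat\pi(x)=\exp\Big(\sum_{u\sim v}\beta_{uv}x_ux_v+\sum_vh_vx_v\Big),\qquad 0\le\beta_{uv}\le\beta,\quad h_v\in\mathbb R,\tag{2}$$

where the first sum is over nearest neighbours. This includes random-field models, arbitrary boundary conditions, and posteriors of an Ising prior under independent noisy observations of the sites.

For an $s$-cube $\Lambda$, consider the zero-field model with coupling $\beta$ on the full annulus $\Lambda^{+s}\setminus\Lambda\subset\mathbb Z^D$. Let $Z_s^{+\pm}$ be its partition function with spins $+$ on $\Lambda$ and $\pm$ outside $\Lambda^{+s}$. The interface free energy is $\tau_\beta(s)=\log(Z_s^{++}/Z_s^{+-})$.

**Corollary 5.1.** *The model (2) satisfies Assumption 2.1 with $\kappa=2+2\max_{s\le L}\tau_\beta(s)$. Hence, if $\tau_\beta(s)=o(\log s)$, an exact sample and an $e^{\pm n^{-c}}$-approximation of $Z$ can be computed in expected time $n^{1+o(1)}$, for any fixed $c$. For $D=2$ this holds for all $\beta\le\beta_c$, uniformly in the couplings and fields.*

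For $D=3$, hyperscaling predicts that $\tau_{\beta_c}(s)$ is bounded. We do not prove this, so the critical three-dimensional statement is conditional.

### 5.2 The optimal flow matching field

Take the Gaussian path of [24], also used in [6], with $\sigma_t=1-(1-\sigma_{\min})t$. The global minimizer of the flow matching objective is

$$v_t(z)=\frac{m_t(z)-(1-\sigma_{\min})z}{\sigma_t},\qquad m_t(z)=\mathbb E[X\mid tX+\sigma_tG=z],$$

where $X\sim\pi$ and $G$ is an independent standard Gaussian vector.

**Corollary 5.2.** *Let $\pi$ be given by (2) with $\tau_\beta(s)=o(\log s)$, for instance the critical planar Ising model. For any fixed $c$, and any $t$ and $z$, all coordinates of $v_t(z)$ can be computed to within $n^{-c}/\sigma_t$ in total expected time $n^{1+o(1)}$.*

### 5.3 Four-state Potts model

Here $D=2$, $q=4$ and $\hat\pi(x)=\exp(\beta\sum_{u\sim v}\mathbf 1\{x_u=x_v\})$, at the critical point $\beta=\log3$.

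**Corollary 5.3.** *This model satisfies Assumption 2.1 with $\kappa=O(\log n)$. After polynomial-time training, each exact sample takes expected time $O(n)$.*

### 5.4 Field systems

The method also handles continuous spins, such as a $\phi^4$ model with a bounded field.

**Corollary 5.4.** *Let spins lie in $[-1,1]$. Let each $\log\psi_v$ be a polynomial of fixed degree, with coefficients of size $O(\log n)$. If the total variation bound of Assumption 2.1 holds with $\kappa=o(\log n)$, then an exact sample can be drawn in expected time $n^{1+o(1)}$. Here integrating or sampling a single-site conditional density counts as one operation.*

## 6 Conclusion

**Summary.** Under scale-free mixing, a learned annealing path removes critical slowing down from both training and sampling. The guarantee is non-asymptotic, holds in every dimension, and gives exact samples.

**Limitations and Future Work.** The constant $C(D)$ is enormous, so the construction settles a complexity question and is not yet a practical algorithm. We have not shown that gradient descent on a neural network finds a comparable flow. Assumption 2.1 concerns worst-case boundary conditions. It is not expected to hold with small $\kappa$ at phase coexistence or above the upper critical dimension, and we have not verified it for critical $\phi^4$ or gauge theories. A version involving only typical boundary conditions could cover more of these cases.

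## References

[1] M. Albergo, G. Kanwar, P. Shanahan. Flow-based generative models for Markov chain Monte Carlo in lattice field theory. arXiv:1904.12072.

[2] M. Bal, M. Mariën, J. Haegeman, F. Verstraete. Renormalization group flows of Hamiltonians using tensor networks. *Phys. Rev. Lett.*, 2017.

[3] G. Bandini, G. Biroli, P. Charbonneau, A. Gambassi. Overcoming critical slowing down in frustrated spin systems by learned multiscale sampling. arXiv:2608.31114.

[4] N. Borgnia, J.-H. Chung, J. Shapiro. Comparing the Lee-Yang gap with the mass gap in the sub-critical planar Ising model. arXiv:2609.25348.

[5] A. Brandt, D. Ron. Renormalization multigrid (RMG). *J. Stat. Phys.*, 2001.

[6] A. Cabezas, L. Sharrock, C. Nemeth. Markovian Flow Matching: Accelerating MCMC with continuous normalizing flows. *NeurIPS*, 2024.

[7] K. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. *J. ACM*, 1995.

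[8] L. Del Debbio, J. Marsh Rossney, M. Wilson. Efficient modelling of trivializing maps for lattice $\phi^4$ theory using normalizing flows. arXiv:2105.12481.

[9] J. Ding, J. Song, R. Sun. A new correlation inequality for Ising models with external fields. *Probab. Theory Relat. Fields*, 2023.

[10] H. Duminil-Copin, V. Sidoravicius, V. Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. arXiv:1505.04159.

[11] OpenAI. Buffered comparison and stopping-band resolution in critical Ising. Preprint, 2026.

[12] G. Evenbly, G. Vidal. Tensor network renormalization. arXiv:1412.0732.

[13] W. Feng, H. Guo, Y. Zhang. An $\tilde O(n^2)$-time sampler for zero-field ferromagnetic Ising models. arXiv:2609.26197.

[14] M. Gabrié, G. Rotskoff, E. Vanden-Eijnden. Adaptive Monte Carlo augmented with normalizing flows. *PNAS*, 2022.

[15] F. Guth, E. Lempereur, J. Bruna, S. Mallat. Conditionally strongly log-concave generative models. arXiv:2306.00181.

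[16] R. Gheissari, E. Lubetzky. Mixing times of critical 2D Potts models. arXiv:1607.02182.

[17] J. Goodman, A. Sokal. Multigrid Monte Carlo method: conceptual foundations. *Phys. Rev. D*, 1989.

[18] A. Hasenfratz, E. Neil, L. Parato, N. Schwartz. Renormalization-guided cascade upscaling for lattice field generation. arXiv:2608.28581.

[19] D. Haussler, E. Welzl. $\varepsilon$-nets and simplex range queries. *Discrete Comput. Geom.*, 1987.

[20] S. Hayakawa, H. Oberhauser, T. Lyons. Positively weighted kernel quadrature via subsampling. arXiv:2107.09597.

[21] T. Kennedy, S. Rychkov. Tensor RG approach to high-temperature fixed point. arXiv:2107.11464.

[22] S. Karlin, Y. Rinott. Classes of orderings of measures and related correlation inequalities I. *J. Multivariate Anal.*, 1980.

[23] X.-J. Li, A. Sokal. Rigorous lower bound on the dynamic critical exponents of the Swendsen–Wang algorithm. *Phys. Rev. Lett.*, 1989.

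[24] Y. Lipman, R. Chen, H. Ben-Hamu, M. Nickel, M. Le. Flow matching for generative modeling. *ICLR*, 2023.

[25] E. Lubetzky, A. Sly. Critical Ising on the square lattice mixes in polynomial time. *Comm. Math. Phys.*, 2012.

[26] T. Marchand, M. Ozawa, G. Biroli, S. Mallat. Wavelet conditional renormalization group. arXiv:2207.04941.

[27] T. Miao. Near-linear-time sampling of the ferromagnetic Ising model at the tree uniqueness threshold. arXiv:2611.04786.

[28] R. Neal. Annealed importance sampling. *Stat. Comput.*, 2001.

[29] A. Singha, J. Kauffmann, E. Cellini, K. Jansen, S. Nakajima. Scalable generative sampling and multilevel estimation for lattice field theories near criticality. arXiv:2604.10209.

[30] H. Wu, J. Köhler, F. Noé. Stochastic normalizing flows. *NeurIPS*, 2020.

## A Proof of Theorem 3.1

### A.1 The order and the removal of a factor

An *increasing path* is a strictly increasing sequence of cubes of one level in which consecutive cubes are neighbours. A single cube counts as a path.

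**Lemma A.1.** *An increasing path has at most $\rho$ cubes.*

*Proof.* A path with $\rho+1$ cubes spans at most $K$ consecutive indices in each direction. It therefore meets at most $2^D$ parents. Its cubes with a given parent are consecutive in the path. Their colours increase strictly, because neighbours have different colours. So there are at most $2^D$ cubes per parent, and at most $4^D=\rho$ in all, a contradiction. ∎

**Lemma A.2.** *Let $Q$ have level $j$ and satisfy (1). Let $\mathcal F$ be a set of factors that contains $g_Q$ and every earlier factor located in $Q^{+3\ell_j}$. Suppose that no factor of $\mathcal F$ later than $g_Q$ has scope meeting $U_Q$. Let $F$ be the product of the factors in $\mathcal F\setminus\{g_Q\}$.*

*Then $F$ is $H_Q$ times a function that does not depend on $x_{U_Q}$. For every configuration outside $U_Q$, either both sums below vanish, or its restriction $\xi$ is admissible and*

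$$\sum_{x_{U_Q}}Fg_Q=c_Q(\xi)\sum_{x_{U_Q}}F.$$

*Proof.* The set $\mathcal F$ contains all the factors of $H_Q$. The scopes of the other factors of $F$ avoid $U_Q$:

- For later factors, this is assumed.
- An earlier factor of level $j$ has a scope made of cubes that precede $Q$.
- A factor of lower level outside $H_Q$ is located more than $\ell_j$ from $U_Q$, and its scope lies within $\ell_{j-1}$ of its location.

Since $g_P(x)>0$ implies $x_P\in\mathcal D_P$, the product $F$ vanishes unless $\xi$ is admissible. The identity now follows from the definition of $c_Q$. ∎

### A.2 Exactness

Assume that (1) holds for all cubes. The tolerances sum to

$$\sum_{j=1}^JK^{D(J+1-j)}\delta_j\le\varepsilon\sum_{i\ge1}(K^D/\gamma)^i\le\varepsilon .$$

Let $\hat\pi^{(k)}$ be $\hat\pi$ times the first $k$ learned factors, and let $g_Q$ be the $k$th. Lemma A.2, applied to the factors of $\hat\pi^{(k)}$, gives

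$$\sum_{x_{U_Q}}\hat\pi^{(k)}=c_Q(\xi)\sum_{x_{U_Q}}\hat\pi^{(k-1)}.\tag{3}$$

Summing over the remaining spins and iterating gives $\hat Z=e^{\pm\varepsilon}Z$.

We claim that, when $k$ learned factors remain, the state $X$ and weight $w$ of the sampler satisfy

$$\mathbb E[w\,\mathbf 1\{X=x\}]=\hat\pi^{(k)}(x)/\hat Z.$$

This holds initially. If it holds for $k$, then $\hat\pi^{(k)}(X)>0$, so the next update is well defined. By Lemma A.2, that update draws from the conditional law of $\hat\pi^{(k-1)}$ on $U_Q$. Dividing $w$ by $c_Q(\xi)$ and using (3) proves the claim for $k-1$.

At the end, $w=e^{\pm\varepsilon}$ and $\mathbb E[w\mathbf 1\{X=x\}]=\hat\pi(x)/\hat Z$. This proves the distributional statements in part 2.

### A.3 Annuli have low rank

For a nonnegative matrix $A$, let $\operatorname{rk}_\eta(A)$ be the least rank of a matrix $R=e^{\pm\eta}A$. Multiplying $A$ on either side by a nonnegative matrix cannot increase $\operatorname{rk}_\eta$.

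Fix a cube $Q$ of level $1\le j\le J$ and a pattern $b$ on $B=B_Q$. Write $\ell=\ell_j$ and $S=Q^{+\ell/2}\setminus(Q\cup B)$. For patterns $a$ on $Q$ and $y$ outside $Q^{+\ell/2}\cup B$, define

$$W(a,y)=\sum_{x_S}\ \prod_{v:\ \text{the scope of }\psi_v\text{ meets }S}\psi_v(a,b,x_S,y).$$

**Lemma A.3.** *Under Assumption 2.1, for $0<\eta\le1$,*

$$\log\operatorname{rk}_\eta(W)\le C\kappa\big(1+\kappa^{-1}\log(2/\eta)\big)^{1-1/D}.$$

*Proof.* We show that, for every power of two $k\ge4$,

$$\log\operatorname{rk}_\eta(W)\le C\big(\kappa k^{D-1}+k^{-1}\log(2/\eta)\big).\tag{4}$$

The lemma follows by taking $k$ of order $(1+\kappa^{-1}\log(2/\eta))^{1/D}$.

If $\ell<8k$, then $W$ depends on at most $2D(8k)^{D-1}$ spins of $a$, and (4) follows from $\kappa\ge\log q$. Otherwise put $s=\ell/(8k)$ and divide $S$ into layers

$$Y_i=Q^{+is}\setminus(Q^{+(i-1)s}\cup B),\qquad 1\le i\le4k.$$

Let $Y_0=Q$, and let $Y_{4k+1}$ be the domain of $y$. Each layer of $S$ is a union of at most $N=2D(16k)^{D-1}$ cubes of side $s$. Apart from $B$, an interaction involves at most two consecutive layers. Hence $W=E_1\cdots E_{4k+1}$, where $E_i$ is a positive matrix indexed by patterns on $Y_{i-1}$ and $Y_i$.

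*Step 1: cross-ratios.* For $i\in\{2,6,\dots,4k-2\}$, put $G=E_{i-1}E_iE_{i+1}E_{i+2}$. Then

$$p_{uv}(z)=\frac{(E_{i-1}E_i)(u,z)\,(E_{i+1}E_{i+2})(z,v)}{G(u,v)}$$

is the law of the spins on $Y_i$, given $b$ and the patterns $u,v$ on $Y_{i-2},Y_{i+2}$.

Couple two such laws by revealing the $s$-cubes of $Y_i$ one at a time. Suppose that the two copies agree so far. The next cube $\Lambda$ satisfies $\Lambda^{+s}\subset Y_{i-1}\cup Y_i\cup Y_{i+1}\cup B$. Its two conditional laws are therefore mixtures of laws compared in Assumption 2.1. The common pinned set consists of the neighbours of $\Lambda$ that lie in $B$ or have been revealed. By convexity of total variation, the copies can be made to agree on $\Lambda$ with probability at least $e^{-\kappa}$. Thus

$$\sum_z\sqrt{p_{uv'}(z)p_{u'v}(z)}\ \ge\ \sum_z\min\{p_{uv'}(z),p_{u'v}(z)\}\ \ge\ e^{-\kappa N}.$$

For every $z$ we also have

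$$G(u,v)G(u',v')\,p_{uv}(z)p_{u'v'}(z)=G(u,v')G(u',v)\,p_{uv'}(z)p_{u'v}(z).$$

Take square roots, sum over $z$, and apply Cauchy–Schwarz on the left. Exchanging $v$ and $v'$ gives the reverse bound. We obtain

$$\frac{G(u,v)G(u',v')}{G(u,v')G(u',v)}=e^{\pm\Delta},\qquad \Delta=2\kappa N.\tag{5}$$

*Step 2: products.* Fixing $u'$ and $v'$ in (5) shows that, after positive row and column scalings, each of the $k$ matrices $G$ has entries in $[e^{-\Delta},e^\Delta]$. Call the scaled matrices $\Gamma_1,\dots,\Gamma_k$. Up to row and column scalings, $E_1\cdots E_{4k}$ equals

$$P(u,v)=\mathbb E\big[\Gamma_1(u,z_1)\Gamma_2(z_1,z_2)\cdots\Gamma_k(z_{k-1},v)\big]\ge e^{-k\Delta},$$

where the $z_i$ are independent with suitable laws $\nu_i$.

For $1<i<k$, the operator $\Gamma_i:L^2(\nu_i)\to L^2(\nu_{i-1})$ has Hilbert–Schmidt norm at most $e^\Delta$. For any integer $p\ge1$, it is therefore the sum of an operator of rank at most $p$ and an operator $\Gamma_i'$ of norm at most $e^\Delta/\sqrt p$. By telescoping,

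$$\Gamma_2\cdots\Gamma_{k-1}-\Gamma_2'\cdots\Gamma_{k-1}'$$

has rank at most $kp$.

The functions $\Gamma_1(u,\cdot)$ and $\Gamma_k(\cdot,v)$ have $L^2$ norm at most $e^\Delta$. So $P$ is approximated by a matrix of rank at most $kp$, with entrywise error at most $e^{k\Delta}p^{-(k-2)/2}$. The relative error is at most $e^{2k\Delta}p^{-k/4}$. For $p=\lceil e^{8\Delta}(2/\eta)^{4/k}\rceil$ this is at most $\eta/2$. Hence $\operatorname{rk}_\eta(W)\le\operatorname{rk}_\eta(P)\le kp$, which proves (4). ∎

### A.4 The learned models inherit the rank bound

Put $\eta_j=\delta_j/(8T)=2(3K)^D\delta_{j-1}$.

**Lemma A.4.** *If (1) holds at all levels below $j$, then $\operatorname{rk}_{\eta_j}(M_{Q,b})\le\operatorname{rk}_{\delta_0}(W)$.*

*Proof.* Set $S_0=S$. For $1\le i<j$, let $S_i$ be the union of all increasing paths of level $i$ that start at a cube meeting $S_{i-1}$. These sets increase with $i$. For a cube $P$ of level $i$, the definition gives two properties:

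- (a) If $P\subset S_i$, then $U_P\subset S_i$.
- (b) If the scope of $g_P$ meets $S_i$, then $P\subset S_i$.

By Lemma A.1, $S_i\subset S_{i-1}^{+\rho\ell_i}$. Since $\rho\sum_{i<j}\ell_i\le2\rho\ell_{j-1}=\ell/2$, we have $S_{j-1}\subset Q^{+\ell}$.

Every site of $S_0$ lies in a level-$j$ cube later than $Q$. Because cubes are ordered first by their parents, this property passes from $S_{i-1}$ to $S_i$. Consequently

$$S_{j-1}\subset U_Q\setminus Q.\tag{6}$$

Now start from the factors of $H_Q$. Remove, in reverse order, every $g_P$ such that $P$ has some level $1\le i<j$ and $P\subset S_i$. Lemma A.2 applies at each removal, for the following reasons.

- All earlier factors located in $P^{+3\ell_i}\subset Q^{+2\ell}$ are still present.
- Suppose that a later factor of $H_Q$, of level $i'\ge i$, has scope meeting $U_P$. By (a), its scope meets $S_{i'}$. By (b), it has already been removed.

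By (a) and (6), the sum defining $M_{Q,b}$ includes a sum over $x_{U_P}$. Each removal therefore changes every entry by a factor $e^{\pm\delta_i}$. At most $(3K^{j-i})^D$ factors of level $i$ are removed. The total logarithmic error $\zeta$ satisfies

$$\zeta+\delta_0\le\sum_{0\le i<j}(3K^{j-i})^D\delta_i\le2(3K)^D\delta_{j-1}=\eta_j .$$

By (b), the only remaining factors whose scopes meet $S$ are the original interactions in $W$. Every other remaining factor has a scope of diameter less than $3\ell_{j-1}\le\ell/2$. With $b$ fixed, it depends on $a$ alone or on $y$ alone. Hence

$$M_{Q,b}(\xi,a)=e^{\pm\zeta}\sum_y\Phi_{\rm out}(\xi,y)\,W(a,y)\,\Phi_{\rm in}(a)$$

for nonnegative $\Phi_{\rm out}$ and $\Phi_{\rm in}$. Replacing $W$ by an $e^{\pm\delta_0}$-approximation of least rank proves the lemma. ∎

### A.5 Sparse positive quadrature

The following algorithm is given a bound on the rank, but not the low-rank approximation itself.

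**Lemma A.5.** *Let $A$ be a nonnegative matrix with $m$ columns and $\operatorname{rk}_\eta(A)\le r$. Let $T\ge1$ be an integer with $T\eta\le1/20$. A randomized algorithm finds $g\ge0$ such that*

$$Ag=e^{\pm8T\eta}A\mathbf 1,\qquad |\operatorname{supp}g|\le TN,\qquad N=\big\lceil(1+r\log(m+1))(m/\eta)^{1/T}\big\rceil.$$

*Its expected time is polynomial in the dimensions of $A$, in $TN$ and in $\log(1/\eta)$.*

*Proof.* If $A=0$, return $g=0$. Otherwise delete zero rows and columns, and scale the rows so that $A\mathbf 1=\mathbf 1$. Let $\mu_a\le1$ be the largest entry of column $a$. Divide that column by $\mu_a$ to obtain a matrix $\bar A$. Fix $R=e^{\pm\eta}\bar A$ of rank at most $r$, and put $\theta=(\eta/m)^{1/T}$.

We maintain vectors $f,u\ge0$, starting from $f=0$ and $u=\mu$. After $i\le T$ rounds they will satisfy

$$|\operatorname{supp}f|\le iN,\qquad \|u\|_1\le m\theta^i,\qquad \|\bar A(f+u)-\mathbf 1\|_\infty\le5i\eta.\tag{7}$$

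If $u=0$, nothing further is needed. Otherwise draw $N$ independent indices with probabilities proportional to $u$, and let $I$ be the set drawn. Solve the linear program

$$\min\Big\{\sum_{a\notin I}w_a:\ w\in[0,2]^m,\ \|\bar Aw-\bar Au\|_\infty\le4\eta\Big\},$$

with its data rounded to $O(\log(m/\eta))$ bits, so that no constraint changes by more than $\eta$. If the value is at most $\theta\|u\|_1$, replace $(f,u)$ by $(f+w\mathbf 1_I,\ w\mathbf 1_{I^c})$. This preserves (7). Otherwise draw $I$ again.

We show that each attempt succeeds with probability at least $1-e^{-1}$. The sets $\{a:y^\top R_a>0\}$, as $y$ varies, form a class of VC dimension at most $r$. So there are at most $(m+1)^r$ of them. By a union bound, with probability at least $1-e^{-1}$, the set $I$ meets each one that has $u$-mass greater than $\theta\|u\|_1$. On this event, linear programming duality gives

$$\min_{\substack{w\ge0\\Rw=Ru}}\sum_{a\notin I}w_a=\max_{y:\ y^\top R_a\le\mathbf 1\{a\notin I\}\ \forall a}\ \sum_au_a\,y^\top R_a\ \le\ \theta\|u\|_1 .$$

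Indeed, for feasible $y$ the last sum is at most the $u$-mass of $\{a:y^\top R_a>0\}$, and this set misses $I$.

A minimizer $w$ satisfies $\bar Aw=e^{\pm2\eta}\bar Au$. Since $\bar Au\le5/4$ by (7), we get $\|\bar Aw-\bar Au\|_\infty\le3\eta$ and $\bar Aw\le2$. Every column of $\bar A$ has an entry equal to one, so $w\le2$. Thus $w$ is feasible for the rounded program, and the attempt succeeds.

After $T$ rounds, $\bar Au\le\|u\|_1\le\eta$. Return $g_a=f_a/\mu_a$. Then $\|Ag-\mathbf 1\|_\infty\le6T\eta\le0.3$, which implies $Ag=e^{\pm8T\eta}\mathbf 1$. ∎

### A.6 Running time

**Dictionary sizes.** Let $r$ be the rank bound of Lemma A.3 at $\eta=\delta_0$. Put

$$C_1=3^{D\rho},\qquad T_0=4C_1K^D,\qquad \chi=\max\big\{q,\ (C_2Tr\delta_0^{-1/T})^2\big\},$$

where $C_2=C_2(D)$ is large. We prove by induction along training that every $g_Q(\cdot,b)$ satisfies (1) and has support of size at most $\chi$.

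For a cube already trained,

$$|\mathcal D_Q|\le\chi\prod_{P\text{ an earlier neighbour of }Q}|\mathcal D_P|.$$

If the longest increasing path ending at $Q$ has $i$ cubes, this gives $|\mathcal D_Q|\le\chi^{3^{Di}}$. By Lemma A.1, all existing dictionaries have size at most $\chi^{C_1}$.

The next matrix $M_{Q,b}$ therefore has $m\le\chi^{C_1K^D}$ columns. In particular, $m^{1/T}\le\chi^{1/4}$ and $\log(m+1)\le C\chi^{1/4}$. We have $T\eta_j=\delta_j/8\le1/20$ and $\eta_j\ge\delta_0$. Lemmas A.4 and A.5 give a solution of (1) whose support has size at most

$$CTr\delta_0^{-1/T}\chi^{1/2}\le\chi .$$

This completes the induction.

Our parameters satisfy $\log(2/\delta_0)\le C\kappa\lambda\log\lambda$ and $\lambda\le T\le C\lambda$. Since $D\ge2$, Lemma A.3 gives

$$\log\chi\le C\kappa(\lambda\log\lambda)^{1-1/D}+C\kappa\log\lambda\le C'\kappa(\lambda\log\lambda)^{1-1/D}.$$

Also $J\le\log(1/\delta_0)\le T\delta_0^{-1/T}\le\chi$. It therefore suffices to bound the cost per cube by $\chi^C$.

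**Training.** Store each dictionary pattern as a tuple of indices into the dictionaries of its children. For a cube $P$ of level $j$, let $\Psi_P$ be the product of all factors of level at most $j$ located in $P$. It depends only on $P$ and its neighbours, and we tabulate it on their dictionary patterns. Each entry takes constant time, because

$$\Psi_P=g_P\prod_{P'\text{ a child of }P}\Psi_{P'}.$$

The function $H_Q$ is a product of $O(1)$ such tables from the previous level. All the matrices $M_{Q,b}$ can thus be enumerated in time $\chi^C$, and Lemma A.5 runs in expected time $\chi^C$. Computing $\hat Z$ has the same cost. There are $O(n)$ cubes, which proves part 1.

**Sampling.** Within the same budget, we store $c_Q(\xi)$ and a constant-time alias table for the update of $U_Q$, for every nonzero admissible row. We also store an alias table for $\hat\pi_J$. During the sweep at level $j$, the state is an array of dictionary indices of level $j-1$. An update, or the expansion of an index into those of its children, costs $O(1)$. A proposal therefore costs $O(n)$, which completes part 2.

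**Local changes.** By Lemma A.1, the tables of a level-$j$ cube depend only on random choices and level-$(j-1)$ tables within distance $C\ell_j$. Summing over levels, they depend only on the random choices and interactions within distance $C'\ell_j$. Changing one interaction therefore requires retraining $O(1)$ cubes per level.

**Translation invariance.** Enumerate patterns in a fixed order, and reuse the output of Lemma A.5 whenever an input recurs. The tables of a level-$j$ cube are then determined by its *type*. The type records the relative order of the level-$j$ cubes within distance $C'\ell_j$, and the relative positions of any faces of $V$ or of the root in that window.

There are $O(1)$ types per level. The type of a cube is determined by its parent's type and its position in the parent, so the types can be listed from the root downwards. We train one representative of each type, together with the $O(1)$ cubes of its level on which it depends. This takes total expected time $\chi^C$. The sampler finds the type of each cube from that of its parent in constant time. This proves part 3. ∎

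## B Proofs for the Examples

We use the following crossing estimate. It follows from [10, Theorems 3 and 4, property P5], planar duality and the FKG inequality.

**(RSW)** *For the critical planar random-cluster model with $1\le q\le4$, there is $c>0$ with the following property. For every square $\Lambda$ of side $s$, and every boundary condition on the annulus $\Lambda^{+s}\setminus\Lambda$, with probability at least $c$ no open path crosses the annulus.*

### B.1 Proof of Corollary 5.1

The comparison below is known in closely related forms [4, 11]. We include the argument.

Fix $\Lambda$, $B$ and the spins on $B$. Let $F(a,y)$ be the sum of $\hat\pi$ over the spins in $\Lambda^{+s}\setminus(\Lambda\cup B)$, with $a$ on $\Lambda$ and $y$ outside $\Lambda^{+s}$. Marginalization preserves log-supermodularity [22]. Hence, writing $\pm$ for the constant patterns,

$$f(a,y)=\log\frac{F(a,y)F(-,-)}{F(a,-)F(-,y)}$$

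satisfies $0\le f\le f(+,+)$. The conditional law of $a$ given $y$ is proportional to $F(a,-)e^{f(a,y)}$. All these laws therefore dominate $e^{-f(+,+)}$ times a common probability measure. It suffices to prove that $f(+,+)\le2\tau_\beta(s)$.

Contract $\Lambda$ to a vertex $o$ and the exterior of $\Lambda^{+s}$ to a vertex $z$. Absorb the spins on $B$ into fields. The marginal law of $(x_o,x_z)$ is a two-spin Ising model with coupling $f(+,+)/4$. Add fields at $o$ and $z$ that cancel its effective fields. The covariance of these two spins is then $\tanh(f(+,+)/4)$.

By [9, Corollary 1.3], the covariance of two spins in a finite ferromagnet with arbitrary fields is at most their correlation at zero field. By Griffiths' inequality, this is at most the correlation for the full contracted annulus with all couplings equal to $\beta$, namely

$$\frac{Z_s^{++}-Z_s^{+-}}{Z_s^{++}+Z_s^{+-}}=\tanh\frac{\tau_\beta(s)}2.$$

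This proves the bound on $\kappa$, and Theorem 3.1 gives the running time.

For $D=2$ we may take $\beta=\beta_c$ in (2). By the Edwards–Sokal representation, $Z_s^{+-}/Z_s^{++}$ is the probability of no open crossing when both boundaries of the annulus are wired together. By (RSW), $\tau_{\beta_c}$ is bounded. ∎

### B.2 Proof of Corollary 5.2

The law of $X$ given $tX+\sigma_tG=z$ is (2) with fields $h_v+tz_v/\sigma_t^2$. Train once on this model, and call its normalizing constant $Z$.

Multiplying its density by $1+\mathbf 1\{x_v=1\}$ changes one field. The new normalizing constant $Z_v$ satisfies $(m_t(z))_v=2Z_v/Z-3$. By part 3 of Theorem 3.1, we obtain this number to within $O(\varepsilon)$ in expected time $\Xi$, after which we restore the tables. Repeat for every $v$, with $\varepsilon$ a small multiple of $n^{-c}$. ∎

### B.3 Proof of Corollary 5.3

We use a dominated exploration in the manner of [16, 25]. Let $\Lambda,B,U,x,x'$ be as in Assumption 2.1. Let $\phi$ be the critical random-cluster measure on the edges of $\mathbb Z^2$ touching $U$, with all sites outside $U$ wired together.

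The Edwards–Sokal edge law for $\pi_U^x$ is $\phi$ conditioned on a decreasing event. The event is that edges absent from $V$ are closed, and that no open path joins boundary sites of different colours. The same holds for $x'$. By FKG and monotonicity, revealing edges one at a time with common uniform variables keeps both edge configurations below a configuration $\omega\sim\phi$.

Explore in this way the set $\mathcal K$ consisting of the exterior of $\Lambda^{+s}$ and the sites of $U$ joined to it by $\omega$-open paths within $U$. When the exploration ends, all edges between $\mathcal K$ and $U\setminus\mathcal K$ are closed in all three configurations. Since $x=x'$ on $B$, the two conditional spin laws on $U\setminus\mathcal K$ coincide. The required total variation distance is therefore at most $\phi(\mathcal K\cap\Lambda\ne\emptyset)$.

Any path from the exterior to $\Lambda$ meets the square contour at distance $\lceil s/2\rceil$ from $\Lambda$. The part of this contour in $U$ consists of $O(1)$ segments, which meet $B$ at right angles. Using squares that shrink geometrically towards $B$, cover it by $O(1)$ single sites and $O(\log(2s))$ squares whose surrounding annuli lie in $U\setminus\Lambda$.

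If none of these annuli is crossed and all the single sites are isolated, then $\mathcal K$ misses $\Lambda$. Each of these decreasing events has probability bounded below, by (RSW) or by finite energy. By FKG, they all occur with probability at least $(2s)^{-C}$. Thus $\kappa=O(\log n)$. ∎

### B.4 Proof of Corollary 5.4

Take $\varepsilon=1/n$. As a function of one spin, $\hat\pi$ is proportional to $e^{P}$, where $P$ has bounded degree and $|P|=O(\log n)$ on $[-1,1]$. Taylor expansion approximates $e^P$ to relative error $\varepsilon/(4n)$ by a polynomial of degree $O(\log n)$. Gauss–Legendre quadrature with $q=O(\log n)$ nodes has positive weights and integrates this polynomial exactly. It therefore integrates $e^P$ to within a factor $e^{\pm\varepsilon/n}$.

Replace Lebesgue measure by this quadrature, one site at a time. Every partition function, including those with some spins pinned at nodes, changes by a factor $e^{\pm\varepsilon}$.

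Step 1 of Lemma A.3 applies unchanged to the continuous model. So the discrete model satisfies (5) with $\Delta+4\varepsilon$ in place of $\Delta$. This step is the only use of the total variation bound in Appendix A. Theorem 3.1 therefore holds for the discrete model with parameter $\kappa+1+\log q=o(\log n)$.

After step 4 of Algorithm 1, redraw each spin once from its continuous conditional density. At each redraw, multiply $w$ by the ratio of the single-site integral to its quadrature approximation. The induction in Appendix A.2 shows that the weighted output density is $\hat\pi/\hat Z$, and that $w=e^{\pm2\varepsilon}$. Accepting with probability $we^{-2\varepsilon}$ gives an exact sample. ∎
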